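# A short proof of pathwise uniqueness for stochastic evolution equations with measurable drift, for every initial condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Da Prato, Flandoli, Priola and Röckner proved local pathwise uniqueness for $dX=(AX+B(X))\,dt+dW$ in a Hilbert space, with $B$ Borel and bounded on balls, for almost every initial condition. We give a short proof that works for every initial condition. It consists of one second-moment estimate, obtained from Hermite polynomials, and one dyadic telescoping argument. It uses no Kolmogorov equation, Zvonkin transformation, Sobolev regularity or Itô formula.

## 1. The result

Let $H$ be a real separable Hilbert space with norm $|\cdot|$. Let $W$ be a cylindrical Wiener process on a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t),\mathbb P)$, which we may assume satisfies the usual conditions. We assume:

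**(H)** The operator $A$ is self-adjoint and has an orthonormal basis of eigenvectors, $Ae_k=-\lambda_ke_k$ with $\lambda_k\ge0$. With $S_t=e^{tA}$, the process $G_t=\int_0^tS_{t-r}\,dW_r$ has a continuous $H$-valued version.

Each $S_t$ is then a contraction. Hypothesis 1 of [6] asks that $A$ be self-adjoint and negative definite, with $(-A)^{-1+\delta}$ of trace class for some $\delta\in(0,1)$. This implies (H); see [8, Chapter 5].

A *solution with drift $B$ starting at $x$* is a continuous adapted $H$-valued process $X$ such that, almost surely,
$$X_t=S_tx+\int_0^tS_{t-r}B(X_r)\,dr+G_t,\qquad t\ge0 .$$
Put $\tau_N^X=\inf\{t\ge0:|X_t|\ge N\}$.

**Theorem.** *Assume (H). Let $B,B':H\to H$ be Borel and bounded on balls, and suppose that $B=B'$ on $\{|y|<N\}$. Let $x\in H$ be arbitrary. Let $X$ and $Y$ be solutions with drifts $B$ and $B'$, both starting at $x$, on the same filtered space and with the same $W$. Then, almost surely,*
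$$X_{t\wedge\tau_N^X\wedge\tau_N^Y}=Y_{t\wedge\tau_N^X\wedge\tau_N^Y}\quad\text{for all }t\ge0,\qquad\text{and}\qquad\tau_N^X=\tau_N^Y .$$
*In particular, if $B=B'$ on $H$, then $X$ and $Y$ are indistinguishable.*

### Previous results

For $H=\mathbb R^d$ and bounded drift, pathwise uniqueness is Veretennikov's theorem [14]. In infinite dimensions, Da Prato, Flandoli, Priola and Röckner proved it for bounded $B$ and $\mu$-almost every $x$, where $\mu=N(0,-\frac12A^{-1})$ [5]. The main theorem of their second paper [6] is the Theorem above, under Hypothesis 1 and for $\mu$-almost every $x$. Both proofs rest on maximal $L^p(\mu)$ regularity for a Kolmogorov equation.

The simplest earlier proof I know is that of Da Prato, Flandoli, Röckner and Veretennikov [7]. It treats bounded $B$ and almost every $x$, and also allows a convex gradient term, which we do not consider. Even without that term, it requires:

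- solving an infinite-dimensional Kolmogorov equation with measurable coefficients;
- gradient bounds and maximal $L^2(\mu)$ regularity for its solution;
- an Itô formula for the resulting nonsmooth change of variables;
- integrability of its second derivative along the segments joining the two solutions.

Uniqueness for every $x$ is known under further assumptions on $B$. Examples are Hölder continuity [1, 2, 4], and doubly exponential decay of the coordinates of $B$ together with a weighted bound (Wresch [15], who obtains path-by-path uniqueness). The February 2026 version of [2] records the general bounded measurable case as known for almost all initial conditions, and as beyond the scope of its stochastic sewing method.

### What is new

The proof below needs none of the four ingredients just listed. It also removes the exceptional set of initial conditions, which to my knowledge is new even for bounded $B$.

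The outline comes from Davie's work in $\mathbb R^d$ [9]: remove the drift by Girsanov's theorem, prove an averaged Lipschitz estimate, freeze the unknown on dyadic intervals, and absorb a logarithmic loss. Wresch [15] followed this outline in Hilbert space. Both work path by path, which requires high moments, chaining over the state space and a comparison with Euler schemes. We work in $L^2(\Omega)$ with adapted processes, as in stochastic sewing [10] and its critical version [3], although we need no sewing lemma.

The two contributions are:

1. A short proof of Davie's second-moment estimate for the Ornstein–Uhlenbeck process, with a constant independent of $A$, the dimension and the starting point (Lemma 1). The computation is a Gaussian counterpart of a Fourier argument in [9, Section 2]. For another proof in the Brownian case, see [13].
2. A direct argument showing that this second moment suffices for pathwise uniqueness (Proposition 3).

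### Standard facts

Write $\|\eta\|=(\mathbb E|\eta|^2)^{1/2}$. Besides the strong Markov property of $W$, we use three textbook facts.

**Girsanov's theorem** [8, Chapter 10]. Let $\beta$ be a bounded progressive $H$-valued process that vanishes after some deterministic time. Then
$$\mathcal E(\beta)=\exp\Big(-\int_0^\infty\langle\beta_r,dW_r\rangle-\frac12\int_0^\infty|\beta_r|^2dr\Big)$$
has mean one, and $W+\int_0^\cdot\beta_r\,dr$ is a cylindrical $(\mathcal F_t)$-Wiener process under $\mathcal E(\beta)\,\mathbb P$.

**Density.** Let $\nu$ be a finite Borel measure on $H$. Every Borel map $b:H\to H$ with $|b|\le M$ is an $L^2(\nu)$-limit of $C_b^1$ maps that are bounded by $M$, depend on finitely many coordinates, and have finitely many nonzero coordinates. (Reduce to $\mathbb R^d$ by martingale convergence and projection. Then approximate by a compactly supported continuous map, retract its values onto the ball of radius $M$, and mollify.)

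**Hermite polynomials** [11, Section 1.1]. The normalized Hermite polynomials $P_\alpha$, $\alpha\in\mathbb N_0^d$, form an orthonormal basis of $L^2$ of the standard Gaussian measure on $\mathbb R^d$. Write $|\alpha|=\sum_k\alpha_k$, and let $1_k$ be the $k$-th unit multi-index. If $g\in C_b^1$ has Hermite coefficients $g_\alpha$, then
$$(\partial_kg)_\alpha=\sqrt{\alpha_k+1}\;g_{\alpha+1_k}.\tag{1}$$
If $\xi,\xi'$ are jointly Gaussian standard vectors with $\mathbb E\,\xi_k\xi'_l=\rho_k\delta_{kl}$, then
$$\mathbb E\,P_\alpha(\xi)P_\gamma(\xi')=\delta_{\alpha\gamma}\prod_k\rho_k^{\alpha_k}.\tag{2}$$

## 2. The averaged drift is Lipschitz in mean square

In Sections 2 and 3, $b:H\to H$ is Borel and $|b|\le M$, where $M>0$. Define
$$\Phi_t(y)=\int_0^tS_{t-r}\,b(S_ry+G_r)\,dr .$$

**Lemma 1.** *For all $t\ge0$ and $y,z\in H$,*
$$\|\Phi_t(y)-\Phi_t(z)\|\le5M\sqrt t\,|y-z|.$$

*Proof.* Apply the density statement to the finite measure
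$$\nu=\int_0^t\big[\operatorname{Law}(S_ry+G_r)+\operatorname{Law}(S_rz+G_r)\big]\,dr .$$
Replacing $b$ by $c$ changes each of $\Phi_t(y)$ and $\Phi_t(z)$ by at most $\sqrt t\,\|b-c\|_{L^2(\nu)}$ in $L^2(\Omega)$. Since $A$ is diagonal, we may therefore assume that $H=\mathbb R^d$ and $b\in C_b^1$. By integration along the segment from $y$ to $z$, it then suffices to prove
$$\|\partial_h\Phi_t(y)\|^2\le24M^2t\qquad\text{for all $y$ and all unit vectors }h .$$

*Normalizing the noise.* For $r>0$ put
$$v_k(r)=\int_0^re^{2\lambda_ku}\,du,\qquad V_r=\operatorname{diag}\big(\sqrt{v_k(r)}\big),\qquad\xi_r=V_r^{-1}\int_0^re^{-uA}\,dW_u .$$
Then $\xi_r$ is a standard Gaussian vector and $G_r=S_rV_r\xi_r$. The function $v_k(r)/r$ is nondecreasing and at least $1$. Hence $w(r):=V_r^{-1}h$ satisfies $|w(r)|^2\le1/r$. Also, for $r<s$, the pair $(\xi_r,\xi_s)$ satisfies the hypothesis of (2) with
$$0\le\rho_k=\sqrt{v_k(r)/v_k(s)}\le\sqrt{r/s}.\tag{3}$$

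The function $g^r(\xi)=S_{t-r}\,b(S_ry+S_rV_r\xi)$ is bounded by $M$, and the chain rule gives
$$\partial_h\Phi_t(y)=\int_0^t(\partial_{w(r)}g^r)(\xi_r)\,dr .$$

*One time.* Let $f_\alpha(r)\in\mathbb R^d$ be the Hermite coefficients of $\partial_{w(r)}g^r$. By (1), Cauchy–Schwarz and Parseval's identity,
$$\sum_\alpha\frac{|f_\alpha(r)|^2}{|\alpha|+1}\le|w(r)|^2\sum_{\alpha,k}\frac{\alpha_k+1}{|\alpha|+1}\,|g^r_{\alpha+1_k}|^2=|w(r)|^2\sum_{\gamma\ne0}|g^r_\gamma|^2\le\frac{M^2}{r}.\tag{4}$$

*Two times.* By (2) and (3),
$$\|\partial_h\Phi_t(y)\|^2\le\sum_\alpha\iint_{0<r<s<t}2\,(r/s)^{|\alpha|/2}\,|f_\alpha(r)|\,|f_\alpha(s)|\,dr\,ds .$$
Fix $\alpha$ and write $n=|\alpha|+1\ge1$. By the arithmetic–geometric mean inequality, the integrand is at most
$$(r/s)^{n/2}|f_\alpha(r)|^2+(r/s)^{n/2-1}|f_\alpha(s)|^2 .$$
Integrate the first term in $s$ and the second in $r$, using
$$\int_r^t\Big(\frac rs\Big)^{n/2}ds\le\int_r^\infty\Big(\frac rs\Big)^{n/2}\Big(\frac ts\Big)^{3/4}ds\le\frac{4r}{n}\Big(\frac tr\Big)^{3/4},\qquad\int_0^s\Big(\frac rs\Big)^{n/2-1}dr=\frac{2s}{n}.$$
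Summing over $\alpha$ and applying (4), we obtain
$$\|\partial_h\Phi_t(y)\|^2\le\int_0^t6r\Big(\frac tr\Big)^{3/4}\sum_\alpha\frac{|f_\alpha(r)|^2}{|\alpha|+1}\,dr\le6M^2\int_0^t\Big(\frac tr\Big)^{3/4}dr=24M^2t.\qquad\blacksquare$$

We next allow random arguments and stopping. Fix $x\in H$ and a stopping time $\tau$. Put $Z_t=S_tx+G_t$ and $K=10M$, and define
$$I_{s,t}(\eta)=\int_s^t\mathbf 1_{\{r<\tau\}}\,S_{t-r}\,b(Z_r+S_{r-s}\eta)\,dr .$$

**Corollary 2.** *If $s\le t$ and $\eta,\zeta$ are bounded $\mathcal F_s$-measurable $H$-valued random variables, then*
$$\|I_{s,t}(\eta)-I_{s,t}(\zeta)\|\le K\sqrt{t-s}\,\|\eta-\zeta\| .$$

*Proof.* Let $\sigma$ be a stopping time with values in $[s,t]$. The process $G^\sigma_r=G_{\sigma+r}-S_rG_\sigma$ is the stochastic convolution of $W_{\sigma+\cdot}-W_\sigma$. It is therefore a copy of $G$ independent of $\mathcal F_\sigma$. If $\Phi^\sigma$ denotes $\Phi$ built from $G^\sigma$, then
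$$R_\sigma(\eta):=\int_\sigma^tS_{t-r}\,b(Z_r+S_{r-s}\eta)\,dr=\Phi^\sigma_{t-\sigma}(Z_\sigma+S_{\sigma-s}\eta).$$
Conditioning on $\mathcal F_\sigma$ and applying Lemma 1 gives
$$\|R_\sigma(\eta)-R_\sigma(\zeta)\|\le5M\sqrt{t-s}\,\|\eta-\zeta\|.$$
The claim follows because $I_{s,t}=R_s-R_{(\tau\vee s)\wedge t}$. $\blacksquare$

## 3. The difference equation has only the zero solution

**Proposition 3.** *Let $D$ be a continuous adapted $H$-valued process such that, almost surely, for all $t\geq 0$,*
$$D_t=\int_0^tS_{t-r}\,\beta_r\,dr,\qquad\text{where}\quad\beta_r=\mathbf 1_{\{r<\tau\}}\big(b(Z_r+D_r)-b(Z_r)\big).\tag{5}$$
*Then $D\equiv0$ almost surely.*

The idea is to use Corollary 2 on the first $p$ dyadic scales, and only the boundedness of $b$ on the finer ones. The finer scales produce an error of order $2^{-p/2}$. Over a fixed short time, the first $p$ scales amplify this error by at most $(4/3)^p$, and $4/3<\sqrt2$.

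*Proof.* Put $D_{s,t}=D_t-S_{t-s}D_s=\int_s^tS_{t-r}\beta_r\,dr$. Since $|\beta|\le2M$,
$$|D_{s,t}|\le2M(t-s).\tag{6}$$
In particular $|D_t|\le2Mt$. For $s<t$, let $\Pi_n$ be the partition of $[s,t]$ into $2^n$ equal intervals, and set
$$a_n(s,t)=2^{n/2}\max_{[u,v]\in\Pi_n}\|D_{u,v}\| .$$

**Step 1: freezing $D$.** For $r\in[s,t)$, let $r_n$ be the last point of the partition $\Pi_n$ with $r_n\le r$. Define
$$J_n=\int_s^t\mathbf 1_{\{r<\tau\}}\,S_{t-r}\big(b(Z_r+S_{r-r_n}D_{r_n})-b(Z_r)\big)\,dr .$$
We claim that $J_n\to D_{s,t}$ in $L^2(\Omega)$.

Fix $r$ and put $r_\infty=r$. For $n\le\infty$ let $\beta^n=\beta\,\mathbf 1_{[0,r_n]}$ and
$$U_n=Z_r+S_{r-r_n}D_{r_n}=S_rx+\int_0^rS_{r-u}\,(dW_u+\beta^n_u\,du).$$
By (6), $U_n\to U_\infty$ almost surely. By Girsanov's theorem, the law of $U_n$ under $\mathcal E(\beta^n)\mathbb P$ is the law of $Z_r$ under $\mathbb P$. Moreover $\mathcal E(\beta^n)^{-1}\le e^{4M^2r}\mathcal E(-\beta^n)$. So for Borel $\varphi\ge0$, Cauchy–Schwarz gives
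$$\mathbb E\,\varphi(U_n)\le\big(\mathbb E\,\mathcal E(\beta^n)^{-1}\big)^{1/2}\big(\mathbb E\,\mathcal E(\beta^n)\varphi(U_n)^2\big)^{1/2}\le e^{2M^2r}\|\varphi(Z_r)\| .$$
Taking $\varphi=|b-c|$, with $c:H\to H$ bounded and continuous, we get
$$\limsup_{n\to\infty}\mathbb E\,|b(U_n)-b(U_\infty)|\le2e^{2M^2r}\|(b-c)(Z_r)\| .$$
By density, the right side can be made arbitrarily small. Integrating in $r$ gives $J_n\to D_{s,t}$ in $L^1(\Omega)$. These variables are uniformly bounded, so the claim follows.

**Step 2: telescoping.** We have $J_0=I_{s,t}(D_s)-I_{s,t}(0)$. For $n\ge1$, the integrands of $J_n$ and $J_{n-1}$ differ only on the right halves of the intervals of $\Pi_{n-1}$. Writing $v$ for the midpoint of $[u,w]$, we have
$$J_n-J_{n-1}=\sum_{[u,w]\in\Pi_{n-1}}S_{t-w}\big(I_{v,w}(D_v)-I_{v,w}(S_{v-u}D_u)\big).$$
By Corollary 2, each of these $2^{n-1}$ terms has norm at most
$$K\sqrt{w-v}\,\|D_{u,v}\|\le2^{-n}K\sqrt{t-s}\;a_n(s,t).$$
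Together with Step 1, this proves that for all $s<t$,
$$\|D_{s,t}\|\le K\sqrt{t-s}\,\Big(\|D_s\|+\frac12\sum_{n\ge1}a_n(s,t)\Big).\tag{7}$$

**Step 3: summing over scales.** Fix $s<t$ and write
$$\ell=t-s,\qquad\kappa=K\sqrt\ell,\qquad m=\sup_{s\le r\le t}\|D_r\|,\qquad a_n=a_n(s,t),\qquad\Sigma=\sum_{n\ge0}a_n .$$
Suppose that $\kappa\le1/4$. For every $n\ge0$ we have two bounds:
$$a_n\le2M\ell\,2^{-n/2},\qquad\qquad a_n\le\kappa m+\frac\kappa2\,2^{-n/2}\,\Sigma.\tag{8}$$
The first follows from (6), and shows that $\Sigma<\infty$. For the second, apply (7) to each $[u,v]\in\Pi_n$, noting that $K\sqrt{v-u}=2^{-n/2}\kappa$ and $a_j(u,v)\le2^{-n/2}a_{n+j}$.

Let $p\ge1$ be an integer. Use the second bound for $n<p$ and the first for $n\ge p$. Since $\sum_{n\ge0}2^{-n/2}<4$,
$$\Sigma\le p\kappa m+2\kappa\Sigma+8M\ell\,2^{-p/2},\qquad\text{hence}\qquad\tfrac12\Sigma\le p\kappa m+8M\ell\,2^{-p/2}.$$
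Inserting this into the second bound of (8) with $n=0$ gives
$$\|D_{s,t}\|\le(\kappa+p\kappa^2)\,m+2M\ell\,2^{-p/2}.\tag{9}$$

**Step 4: iteration.** Let $\theta=(5K)^{-2}$. Since $D_0=0$, it suffices to show that $D_{t_0}=0$ almost surely implies $D=0$ on $[t_0,t_0+\theta]$ almost surely.

Fix $p\geq 1$. For $0\le j\le p$ put
$$t_j=t_0+j\theta/p,\qquad m_j=\sup_{t_0\le r\le t_j}\|D_r\|<\infty,\qquad\varepsilon=\frac{2M\theta}{p}\,2^{-p/2}.$$
On intervals of length at most $\theta/p$ we have $\kappa\le\frac15$ and $\kappa+p\kappa^2\le\frac15+\frac1{25}<\frac14$. For $t\in(t_j,t_{j+1}]$, inequality (9) therefore gives
$$\|D_t\|\le\|D_{t_j}\|+\|D_{t_j,t}\|\le m_j+\tfrac14m_{j+1}+\varepsilon .$$
Hence $m_{j+1}\le\frac43(m_j+\varepsilon)$. Since $m_0=0$,
$$\sup_{t_0\le r\le t_0+\theta}\|D_r\|=m_p\le p\Big(\frac43\Big)^p\varepsilon=2M\theta\Big(\frac89\Big)^{p/2}.$$
Let $p\to\infty$ and use the continuity of $D$. $\blacksquare$

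## 4. Proof of the Theorem

Fix $T>0$. Put
$$\tau=\tau_N^X\wedge\tau_N^Y\wedge T,\qquad b=B\,\mathbf 1_{\{|\cdot|<N\}}=B'\,\mathbf 1_{\{|\cdot|<N\}},\qquad\gamma_r=\mathbf 1_{\{r<\tau\}}\,b(Y_r).$$
The map $b$ is bounded and Borel. By Girsanov's theorem, $\widetilde W=W+\int_0^\cdot\gamma_r\,dr$ is a cylindrical $(\mathcal F_t)$-Wiener process under the equivalent measure $\widetilde{\mathbb P}=\mathcal E(\gamma)\mathbb P$. Define
$$Z_t=S_tx+\int_0^tS_{t-r}\,d\widetilde W_r=S_tx+\int_0^tS_{t-r}\gamma_r\,dr+G_t,$$
$$D_t=\int_0^t\mathbf 1_{\{r<\tau\}}\,S_{t-r}\big(b(X_r)-b(Y_r)\big)\,dr .$$

For $r<\tau$ we have $B(X_r)=b(X_r)$ and $B'(Y_r)=b(Y_r)$. The equations for $X$ and $Y$ therefore give
$$Y_t=Z_t\quad\text{and}\quad X_t=Z_t+D_t\qquad\text{for }t\le\tau .$$
Thus $D$ satisfies (5). Proposition 3, applied with $\widetilde{\mathbb P}$ and $\widetilde W$, gives $D\equiv0$ almost surely under $\widetilde{\mathbb P}$, and hence under $\mathbb P$. So $X=Y$ on $[0,\tau]$. Letting $T\to\infty$ through the integers proves the first assertion.

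Let $\sigma=\tau_N^X\wedge\tau_N^Y$. If $\sigma=\infty$, both exit times are infinite. If $\sigma<\infty$, then by continuity one of $X_\sigma,Y_\sigma$ has norm at least $N$. Since $X_\sigma=Y_\sigma$, both do, and so $\tau_N^X=\tau_N^Y=\sigma$.

Finally, if $B=B'$ on $H$, let $N\to\infty$. The exit times tend to infinity because the paths are continuous, so $X$ and $Y$ are indistinguishable. $\blacksquare$

## 5. Remarks

**Time-dependent drifts.** The same proof applies to Borel drifts $B(t,y)$ that are bounded on bounded sets. In Lemma 1, approximate on $[0,t]\times H$; the computation uses no regularity of $g^r$ in $r$. In Corollary 2, apply Lemma 1 conditionally to $b(\sigma+\cdot,\cdot)$. Nothing else changes. With $H=\mathbb R^d$ and $A=0$, this gives Veretennikov's uniqueness theorem for additive Brownian noise.

**Strong solutions.** For bounded Borel $B$, Girsanov's theorem gives a weak solution from every $x$ on each interval $[0,T]$. The Yamada–Watanabe theorem for mild solutions [12] states that weak existence and pathwise uniqueness imply strong existence. Hence the equation has a unique strong solution for every $x\in H$.
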